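\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[text={14.5cm,22cm},centering]{geometry}
\usepackage{amsmath,amssymb,stmaryrd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bA}{\mathbb{A}}
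\newcommand{\bB}{\mathbb{B}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\jump}{\llbracket\gamma\rrbracket}

\title[Muskat problem with contact points at critical regularity]{Global well-posedness for the 2D one-phase Muskat problem with contact points at critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a Darcy flow driven by gravity and surface tension in a vessel with vertical walls, with moving contact points and dynamic contact angles. Bocchi, Castro and Gancedo obtained a priori estimates for smooth solutions that are close to equilibrium together with two time derivatives. We prove global existence, uniqueness and exponential convergence, at the optimal rate, for Lipschitz surfaces that are close to equilibrium only in the scale-invariant Zygmund norm. The slope of the perturbation may be arbitrarily large, no compatibility condition is required, and both the initial and the equilibrium contact angles may take any value in $(0,\pi)$. We also prove local well-posedness for every $C^1$ initial surface. The proof rests on a resolvent estimate in H\"older spaces which is uniform over Lipschitz fluid domains.
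\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study an incompressible fluid lying below a dry region in a porous medium, or in a Hele-Shaw cell, bounded by a rigid vessel. With viscosity, permeability and density set to one, the velocity $u$ and the pressure $p$ satisfy
\begin{equation}\label{darcy}
\nabla\cdot u=0,\qquad u=-\nabla p-g(0,1)\qquad\text{in }\Omega_{h(t)},
\end{equation}
where $g\ge0$ is the gravity constant and
\[
\Omega_h=\{(x,y)\ |\ x\in\I=(-1,1),\ h_w(x)<y<h(x)\}.
\]
The bottom $h_w\in C(\overline\I)$ is such that the vessel $\{x\in\I,\ y>h_w(x)\}$ has a $C^1$ boundary, and $h>h_w$ on $\overline\I$. We write $\Gamma$ for the graph of $h$ and $\Gamma_w$ for the rest of $\pa\Omega_h$. The boundary conditions are
\begin{equation}\label{bc}
p=-\sigma\,(a(h'))',\quad \pa_th=u\cdot(-h',1)\quad\text{on }\Gamma,\qquad u\cdot n=0\quad\text{on }\Gamma_w,
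\end{equation}
where $a(s)=s/\sqrt{1+s^2}$ and $\sigma>0$ is the surface tension coefficient.

\subsection{Contact points}
The surface meets the vertical walls at $(\pm1,h(t,\pm1))$, with angles $\omega_\pm$ given by $\cos\omega_\pm=\pm a(h'(t,\pm1))$. These points move when the angles differ from Young's angle:
\begin{equation}\label{contact}
\pa_th(t,\pm1)=F\Big(\frac{\jump}{\sigma}\mp a(h'(t,\pm1))\Big).
\end{equation}
Here $\jump/\sigma\in(-1,1)$, and $F$ is any smooth function with $F(0)=0$ and positive derivative $\dot F(0)$. The origin of this law is discussed in \cite{GT18,BCG}. The case treated in \cite{BCG} is $F(s)=\sigma s$.

A \emph{stationary surface} is a function $h_s\in C^\infty(\overline\I)$ with $h_s>h_w$ such that $\sigma(a(h_s'))'-gh_s$ is constant and $a(h_s'(\pm1))=\pm\jump/\sigma$. There is one for each sufficiently large fluid mass: see \cite[Proposition 2.1]{BCG} for $g>0$, while for $g=0$ it is a circular arc or a segment.

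\subsection{Main results}
Write $h=h_s+\eta$, fix $s_0\in(3/2,2)$ and set
\begin{equation}\label{energy}
\cE_\parallel=\sum_{j=0}^2\|\pa_t^j\eta\|_{H^1}^2,\qquad \cE=\cE_\parallel+\|\eta\|_{H^{s_0}}^2+\|\pa_t\eta\|_{H^{s_0}}^2 .
\end{equation}
Bocchi, Castro and Gancedo \cite[Theorem 1.1]{BCG} proved that a smooth solution with $\cE(0)$ small satisfies a global energy-dissipation bound and decays exponentially. They left the existence of solutions open.

We construct global solutions under a much weaker assumption. For $M>1$ let
\[
\cA_M=\big\{h\in W^{1,\infty}(\I)\ \big|\ \|h'\|_{L^\infty}<M,\ \ M^{-1}<h-h_w<M\text{ on }\overline\I\big\}.
\]
For $0<r\le1$ define the Zygmund seminorm and norm
\[
[f]_{*,r}=\sup_{0<s\le r,\ x\pm s\in\overline\I}\frac{|f(x+s)-2f(x)+f(x-s)|}{s},\qquad \|f\|_*=\|f\|_{L^\infty}+[f]_{*,1}.
\]
Finally, let
\begin{equation}\label{lambda1}
\lambda_1=\min_{v}\ \frac{\displaystyle\int_\I\Big(\frac{\sigma (v')^2}{(1+(h_s')^2)^{3/2}}+gv^2\Big)dx}{\displaystyle\int_{\Omega_{h_s}}|\nabla\phi_v|^2+\frac{\sigma}{\dot F(0)}\big(v(-1)^2+v(1)^2\big)}>0 .
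\end{equation}
The minimum runs over nonzero $v\in H^1(\I)$ with zero mean, and $\phi_v$ is harmonic with $\nabla\phi_v\cdot(-h_s',1)=v$ on $\Gamma$ and $\nabla\phi_v\cdot n=0$ on $\Gamma_w$.

The following statement summarizes our results. Solutions are defined in Definition \ref{def-sol}, and the full statements are Theorems \ref{th-local}, \ref{th-global} and \ref{th-energy}.

\begin{theorem}\label{th-intro}
Let $h_s$ be a stationary surface and let $M$ be any number such that $h_s\in\cA_M$. There exist $\alpha\in(1/2,1)$ and $\eps,C>0$ with the following property. If
\[
h_0=h_s+\eta_0\in\cA_M,\qquad \int_\I\eta_0=0,\qquad \|\eta_0\|_*\le\eps,
\]
then \eqref{darcy}--\eqref{contact} has a global solution $h=h_s+\eta$ with $h(0)=h_0$. It belongs to $C^\infty((0,\infty);C^{2+\alpha}(\overline\I))$ and satisfies
\[
\|\eta(t)\|_{C^{2+\alpha}}\le C\big(1+t^{-(1+\alpha)/3}\big)e^{-\lambda_1t}\|\eta_0\|_*,\qquad t>0 .
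\]
The rate $\lambda_1$ is optimal. The solution is unique among those that, for small times, stay in $\cA_{2M}$ and close to $h_s$ in $\|\cdot\|_*$, and it is a Lipschitz function of $h_0$ in $W^{1,\infty}(\I)$.

Moreover, every $h_0\in C^1(\overline\I)$ with $h_0>h_w$ gives rise, for some $T>0$, to a unique solution in $C([0,T];C^1(\overline\I))$.
\end{theorem}

\begin{remark}\label{rem-data}
The principal part of the system is invariant under $h\mapsto\ell^{-1}h(\ell^3t,\ell x)$, and so are the Lipschitz and Zygmund seminorms. Since
\[
\|f\|_*\le C\min\big(\|f\|_{W^{1,\infty}},\|f\|_{H^{3/2}}\big),
\]
the theorem covers all small Lipschitz perturbations. These include surfaces with corners and all the data considered in \cite{BCG}. It also covers perturbations with large slope and small $H^{3/2}$ norm. For example, with $\chi_n$ as in \eqref{logcut} and arbitrary $p_\pm\in\R$, take
\[
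\eta_0'(x)=p_-\chi_n(4^n(x+1))+p_+\chi_n(4^n(x-1)).
\]
The slopes are bounded independently of $n$, and $\|\eta_0\|_{H^{3/2}}\to0$. Thus the two initial contact angles can be prescribed freely in $(0,\pi)$, whatever Young's angle is.
\end{remark}

For regular data we also recover the bounds displayed in \cite[Theorem 1.1]{BCG}, with $\cE(0)$ finite instead of small; see Theorem \ref{th-energy}. We make no claim about surfaces with large corners.

\subsection{Previous results and main novelties}
Without contact points, the Muskat problem with surface tension is locally well posed in all subcritical spaces $H^s$, by work of Nguyen \cite{Ng}. Dong and Kwon \cite{DK} obtained global solutions of the one-phase problem for small data in those spaces. For two fluids of equal viscosity there is an explicit contour equation. Chen, Hu and Nguyen \cite{CHN1} studied it at the Lipschitz level, and Lazar \cite{La} found global solutions for regular data with large slope and small critical norm. With a viscosity jump and rigid boundaries, local well-posedness is proved in \cite{CHN2} for $C^1$ data with an additional logarithmic modulus of continuity.

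For Darcy flows with moving contact points, Kn\"upfer and Masmoudi \cite{KM} treated a prescribed small angle. The dynamic law \eqref{contact} was analysed by Guo and Tice for the Stokes and Navier--Stokes equations \cite{GT18,GT24}, and the corresponding solutions were constructed in \cite{ZT,GTW}. Recent developments concern droplets \cite{Ya}, a priori estimates in three dimensions \cite{GTY}, and Stokes flow with a fixed small angle \cite{GKLMS}. Maximal regularity was applied to the related Mullins--Sekerka flow with right contact angles in \cite{ARW}. For \eqref{darcy}--\eqref{contact}, the only earlier result we know of is \cite{BCG}, which follows the energy method of Guo and Tice.

Our proof has three main ingredients. First, we integrate the kinematic condition in $x$. This replaces the Dirichlet-to-Neumann operator by the map $\cH(h)$ from the potential to the stream function. We show that $\cH(h)$ is bounded on $C^\alpha$, and smooth in $h\in W^{1,\infty}$, for $\alpha$ slightly above $1/2$. There is room for this because the first singular exponent $\pi/(2\omega)$ of the mixed problem exceeds $1/2$ for every $\omega<\pi$. No $H^2$ estimate at the corners is needed.

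Second, we prove that the linearized operator is sectorial in H\"older spaces. We localize an $L^2$ estimate, as in the Masuda--Stewart method for differential operators \cite{St}. Our operator is nonlocal, but its commutator with a cut-off is controlled by the $\dot H^{1/2}$ seminorm of the cut-off, which can be made small.

Third, we linearize around the initial surface mollified at scale $t^{1/3}$. Smallness in the Zygmund norm makes this operator vary slowly in $\log t$, which allows large slopes. Scale-invariant time-weighted norms for Lipschitz graphs were used by Koch and Lamm \cite{KL}, and approximations at every scale were used by Hershkovits \cite{He} for the mean curvature flow of Reifenberg sets. We also rely on Campanato's comparison argument \cite{Gi}, on H\"older maximal regularity \cite{Si,Lu} and on Angenent's parameter trick \cite{An}.

\subsection{General notation}
A prime is an $x$-derivative, and dots denote derivatives of $a$ and $F$. Function spaces are taken on $\overline\I$ unless stated otherwise. We write $[\cdot]_\beta$ for the H\"older seminorm, $C_0^\beta$ for the functions in $C^\beta$ that vanish at both endpoints, and
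\[
|f|_{1/2}^2=\iint\frac{|f(x)-f(y)|^2}{|x-y|^2}\,dx\,dy,\qquad\|f\|_{H^{1/2}}^2=\|f\|_{L^2}^2+|f|_{1/2}^2 .
\]
We fix a smooth $\xi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We also fix $M>1$ and set
\begin{equation}\label{exponents}
\cA=\cA_{4M},\qquad\nu=\frac{\pi}{\pi+2\arctan4M},\qquad\frac12<\alpha<\nu,\qquad\mu=\frac{1+\alpha}3 .
\end{equation}
The set $\cA$ is open and convex in $W^{1,\infty}$. Constants $C$ depend only on $M$, $\alpha$, the vessel, $F$, the physical parameters and, where it appears, $h_s$. In particular they are uniform for $h\in\cA$ and for time intervals of length $T\le1$. Other dependences are shown by subscripts.

\subsection{Outline of the paper}
Section \ref{sec-form} recasts the system as an evolution equation. Sections \ref{sec-ell} and \ref{sec-res} contain the elliptic and resolvent estimates, and Section \ref{sec-time} the time-dependent theory. Solutions are constructed in Section \ref{sec-constr}, and the main results are proved in Section \ref{sec-main}. Two elementary lemmas are proved in Appendix \ref{app}.

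\section{Potential and stream-function formulations}\label{sec-form}

\subsection{Potential formulation}
The potential $\phi=-p-gy$ is harmonic and has zero normal derivative on $\Gamma_w$. Regarding functions on $\Gamma$ as functions of $x$, its trace is
\[
\Pi(h)=\sigma(a(h'))'-gh .
\]
For $h\in\cA$ the distance from $\Gamma$ to the graph of $h_w$ is bounded below, and the domains $\Omega_h$ are simply connected and uniformly Lipschitz. Given $\varphi\in H^{1/2}$, let $P\varphi\in H^1(\Omega_h)$ be the extension of $\varphi$ with least Dirichlet integral, that is, the variational solution of the mixed problem. Define the bilinear form
\[
\fg(\varphi,\theta)=\int_{\Omega_h}\nabla P\varphi\cdot\nabla P\theta .
\]
Here $P\theta$ may be replaced by any $H^1$ extension of $\theta$. The trace theorem, applied modulo constants, and the weak maximum principle give
\begin{equation}\label{trace}
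C^{-1}|\theta|_{1/2}^2\le\fg(\theta,\bar\theta)\le C|\theta|_{1/2}^2,\qquad\|P\theta\|_{L^\infty}\le\|\theta\|_{L^\infty}.
\end{equation}

\begin{definition}\label{def-sol}
A \emph{solution} on $[0,T]$ is a function $h\in C([0,T]\times\overline\I)$ with $h>h_w$,
\[
h\in C^{1/2}_{\rm loc}((0,T];C^{2+\alpha}),\qquad\pa_th\in C((0,T]\times\overline\I),
\]
which for $t>0$ satisfies \eqref{contact} and
\begin{equation}\label{weak}
\int_\I\pa_th\,\theta\,dx=\fg(\Pi(h),\theta)\qquad\text{for all }\theta\in H^{1/2}.
\end{equation}
\end{definition}

Identity \eqref{weak} is the variational form of \eqref{darcy}--\eqref{bc}, with $u=\nabla P\Pi(h)$. Taking $\theta=1$ shows that mass is conserved.

\subsection{Stream-function formulation}
Let $\Phi\in H^1(\Omega_h)$ be harmonic and let $\Psi$ be its conjugate, $\nabla\Psi=(\pa_y\Phi,-\pa_x\Phi)$. For Lipschitz $V$, Stokes' formula gives
\[
\int_{\Omega_h}\nabla\Phi\cdot\nabla V=\int_{\pa\Omega_h}\Psi\,dV .
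\]
Hence $\Phi$ satisfies the Neumann condition on the arc $\Gamma_w$ if and only if $\Psi$ is constant there. For $\Phi=P\varphi$ we take this constant to be zero and define $\cH(h)\varphi=\Psi|_\Gamma$. Choosing $V(x,y)=\theta(x)$ gives
\begin{equation}\label{gH}
\fg(\varphi,\theta)=-\int_\I(\cH(h)\varphi)\,\theta'\,dx,\qquad\theta\in H^1 .
\end{equation}
Thus \eqref{weak} says that $\pa_th$ has zero mean and that $\int_{-1}^x\pa_th=\cH(h)\Pi(h)$.

We introduce the spaces
\[
X_0=C_0^\alpha\times\R^2,\qquad X_1=\Big\{v\in C^{2+\alpha}\ \Big|\ \int_\I v=0\Big\},
\]
with norms $\|(f,b_-,b_+)\|_0=[f]_\alpha+|b_-|+|b_+|$ and $\|v\|_1=\|v\|_{C^{2+\alpha}}$. A continuous function $v$ with zero mean is always identified with
\[
\Big(\int_{-1}^xv,\ v(-1),\ v(1)\Big)\in X_0 .
\]
Then $X_1$ is compactly embedded in $X_0$. Interpolating the primitive of $v$ between $C^\alpha$ and $C^{3+\alpha}$, we get
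\begin{equation}\label{interp}
\|v\|_{C^1}\le C\|v\|_0^\mu\|v\|_1^{1-\mu}.
\end{equation}
As long as $h(t)\in\cA$, the system is the following equation in $X_0$:
\begin{equation}\label{evo}
\pa_th=\cF(h):=\Big(\cH(h)\Pi(h),\ F\big(\tfrac{\jump}{\sigma}+a(h'(-1))\big),\ F\big(\tfrac{\jump}{\sigma}-a(h'(1))\big)\Big).
\end{equation}
Proposition \ref{prop-H} will show that $\cF$ is a smooth map from $\cA\cap C^{2+\alpha}$ to $X_0$.

\section{Elliptic estimates in $\Omega_h$}\label{sec-ell}

In this section $h\in\cA$ is only Lipschitz and $\Omega=\Omega_h$. Let $D$ be either $\overline\Gamma$ or $\pa\Omega$, and let $H_D^1$ consist of the functions in $H^1(\Omega)$ that vanish on $D$.

\subsection{Morrey estimates}
Write $E_W(z,\rho)=\int_{\Omega\cap B_\rho(z)}|\nabla W|^2$.

\begin{lemma}\label{lem-decay}
There is $\rho_0>0$, independent of $h\in\cA$, with the following property. Let $z\in\overline\Omega$ and $\rho\le\rho_1\le\rho_0$. Suppose that $W\in H_D^1$ satisfies $\int\nabla W\cdot\nabla V=0$ for all $V\in H_D^1$ vanishing outside $B_{\rho_1}(z)$. Then
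\[
E_W(z,\rho)\le C(\rho/\rho_1)^{2\nu}E_W(z,\rho_1).
\]
\end{lemma}

\begin{proof}
Let $S_\rho=\Omega\cap\pa B_\rho(z)$ and let $\pa_s$ be the arclength derivative on it. In each of the three cases below, Wirtinger's inequality gives, for almost every $\rho$,
\begin{equation}\label{wirt}
\|W-m\|_{L^2(S_\rho)}\le\frac\rho\nu\|\pa_sW\|_{L^2(S_\rho)}.
\end{equation}
Here $m=0$ if $B_\rho(z)$ meets $D$, and $m$ is the mean of $W$ on $S_\rho$ otherwise.

(a) $B_\rho(z)\subset\Omega$. Then $S_\rho$ is a circle, and $\nu\le1$.

(b) $z\in\pa\Omega$ and $\rho\le c_0d$, where $d$ is the distance from $z$ to the contact points. For small $c_0$ and $\rho_0$ the ball meets only one of $\Gamma$ and $\Gamma_w$. If $z\in\Gamma$, the arcs of $S_\rho$ avoid the cone of slope $4M$ above $z$. Their angle is therefore at most $\pi+2\arctan4M=\pi/\nu$, and $W$ vanishes at their ends. If $z\in\Gamma_w$, then $S_\rho$ is a single arc of angle at most $\pi/\nu$ when $\rho_0$ is small, because the vessel is $C^1$. On this arc $W-m$ has zero mean or vanishes at both ends.

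(c) $z$ is a contact point. The arcs have angle at most $\pi/2+\arctan4M=\pi/(2\nu)$, and $W$ vanishes at one end at least.

In these cases we test the equation with $W-m$ times radial cut-offs. For almost every $\rho$ we find
\[
E_W(z,\rho)=\int_{S_\rho}(W-m)\pa_\rho W\le\frac\rho{2\nu}\int_{S_\rho}|\nabla W|^2=\frac\rho{2\nu}\,\pa_\rho E_W(z,\rho).
\]
So $\rho^{-2\nu}E_W(z,\rho)$ is nondecreasing in the corresponding range of radii.

For general $z$, let $z_1$ be a nearest boundary point and $z_2$ a contact point nearest to $z_1$. As the radius grows, use (a) with centre $z$ up to radius $|z-z_1|$, then (b) with centre $z_1$ up to radius $c_0|z_1-z_2|$, then (c) with centre $z_2$. Skip any empty range, and stop when the radius is comparable to $\rho_1$. Each of the two changes of centre enlarges the ball by a bounded factor, so it costs only a constant.
\end{proof}

For $0<\beta<\nu$ let $\cM^\beta$ be the Morrey space of vector fields with norm
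\[
\|G\|_{\cM^\beta}=\sup_{z\in\overline\Omega,\ \rho>0}\rho^{-\beta}\|G\|_{L^2(\Omega\cap B_\rho(z))}.
\]
Let $Q_D$ be the orthogonal projection of $L^2(\Omega)^2$ onto $\nabla H_D^1$.

\begin{lemma}\label{lem-morrey}
For $0<\beta<\nu$ we have $\|Q_DG\|_{\cM^\beta}\le C_\beta\|G\|_{\cM^\beta}$.
\end{lemma}

\begin{proof}
Let $\nabla U=Q_DG$ with $\|G\|_{\cM^\beta}=1$. Given $z$ and $\rho\le\rho_0$, let $\nabla Z$ be the projection of $G$ onto the gradients of the functions in $H_D^1$ that vanish outside $B_\rho(z)$. Then $\|\nabla Z\|_{L^2}\le\rho^\beta$, and Lemma \ref{lem-decay} applies to $U-Z$. For $0<\kappa<1$ this gives
\[
E_U(z,\kappa\rho)\le C\kappa^{2\nu}E_U(z,\rho)+C\rho^{2\beta}.
\]
Fix $\kappa$ with $C\kappa^{2\nu}\le\kappa^{2\beta}/2$. The values $e_n$ of $\rho^{-2\beta}E_U(z,\rho)$ at $\rho=\kappa^n\rho_0$ satisfy $e_{n+1}\le e_n/2+C_\beta$. Since $\|\nabla U\|_{L^2}\le\|G\|_{L^2}\le C$, they are bounded.
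\end{proof}

\subsection{Estimates for $\cH(h)$}

\begin{proposition}\label{prop-H}
Let $1/2<\beta<\nu$ and $h\in\cA$. Then $\cH(h)$ maps $C^\beta$ onto $C_0^\beta$, and
\begin{equation}\label{Hiso}
C_\beta^{-1}[\varphi]_\beta\le[\cH(h)\varphi]_\beta\le C_\beta[\varphi]_\beta .
\end{equation}
The map $h\mapsto\cH(h)$ is smooth from $\cA\subset W^{1,\infty}$ to the bounded operators from $C^\beta$ to $C_0^\beta$, and each of its derivatives is bounded on $\cA$.
\end{proposition}

We write $\cK(h)$ for the inverse of $\cH(h)$, which is defined modulo constants.

\begin{proof}
A function $f\in C^\beta(D)$ has a Whitney extension $\widetilde f$ with $|\nabla\widetilde f|\le C[f]_\beta\operatorname{dist}(\cdot,D)^{\beta-1}$; see \cite[Chapter VI]{Stein}. Since $\Omega$ is Lipschitz and $2\beta-2>-1$, we have $\|\nabla\widetilde f\|_{\cM^\beta}\le C_\beta[f]_\beta$. The extension of $f$ with least Dirichlet integral has gradient $\nabla\widetilde f-Q_D\nabla\widetilde f$, so it obeys the same bound by Lemma \ref{lem-morrey}. So does its harmonic conjugate. By Morrey's Dirichlet growth theorem, the conjugate has $C^\beta(\overline\Omega)$ seminorm at most $C_\beta[f]_\beta$.

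With $D=\overline\Gamma$ and $f=\varphi$, this proves the upper bound in \eqref{Hiso}. The function $\cH(h)\varphi$ vanishes at $\pm1$ because $\Psi$ is continuous and vanishes on $\Gamma_w$. Given $\psi\in C_0^\beta$, take instead $D=\pa\Omega$, with $f=\psi$ on $\Gamma$ and $f=0$ on $\Gamma_w$. The harmonic extension of $f$ is the stream function of a potential that satisfies the Neumann condition on $\Gamma_w$. This proves surjectivity and the lower bound.

For $k$ in a ball of $W^{1,\infty}$ whose radius depends only on $M$, the map
\[
\Upsilon(x,y)=\big(x,\ y+\xi(8M(h(x)-y))\,k(x)\big)
\]
is bi-Lipschitz from $\Omega_h$ to $\Omega_{h+k}$ and respects the two parts of the boundary. The matrix $\Sigma_k=\det(D\Upsilon)D\Upsilon^{-1}D\Upsilon^{-T}$ is a convergent power series in $k$ with values in $L^\infty$, and $\Sigma_0=\mathrm{Id}$. Let $\Phi_k$ and $\Psi_k$ be the pull-backs of the potential and the stream function of $\varphi$ in $\Omega_{h+k}$. Take $D=\overline\Gamma$. Then $\Phi_k-\Phi_0\in H^1_D$ and $Q_D(\Sigma_k\nabla\Phi_k)=0$, so
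\[
\nabla\Phi_k=\nabla\Phi_0+Q_D(\mathrm{Id}-\Sigma_k)\nabla\Phi_k=\sum_{n\ge0}\big(Q_D(\mathrm{Id}-\Sigma_k)\big)^n\nabla\Phi_0 .
\]
The series converges in $L^2$ and in $\cM^\beta$, for $k$ in a ball independent of $h$. Moreover, $\nabla\Psi_k$ is the rotation of $\Sigma_k\nabla\Phi_k$ by a right angle. By Morrey's theorem, $k\mapsto\cH(h+k)$ is therefore a power series with radius and bounds uniform in $h\in\cA$.
\end{proof}

\section{Resolvent estimates}\label{sec-res}

In this section the spaces are complexified. For $h\in\cA\cap C^{2+\alpha}$ set
\[
N=1+\|h\|_{C^{2+\alpha}},\qquad c=\sigma\dot a(h'),
\]
and define operators from $X_1$ to $X_0$ by
\[
A_hv=-D\cF(h)v,\qquad A_h^0v=\big(-\cH(h)(cv')',\,0,\,0\big).
\]
The difference $(A_h-A^0_h)v$ consists of $g\cH(h)v-D\cH(h)[v]\Pi(h)$ and of bounded multiples of $v'(\pm1)$. By the chain rule, interpolation and Proposition \ref{prop-H},
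\begin{equation}\label{lot}
C^{-1}\le c\le C,\qquad\|c\|_{C^{1+\alpha}}\le CN,\qquad\|(A_h-A_h^0)v\|_0\le CN\|v\|_{C^1}.
\end{equation}
Thus the contact law is of lower order: at leading order the contact points are pinned.

\subsection{Estimates on a dilated domain}
Dilate $\Omega_h$ by a factor $1/\ell\ge1$, so that $\I$ becomes $\I_\ell=(-1/\ell,1/\ell)$. We keep the notation $P,\fg,\cH,\cK$. By homogeneity, \eqref{trace}, \eqref{gH} and \eqref{Hiso} hold with unchanged constants. In this subsection norms are taken on $\I_\ell$, constants do not depend on $\ell$, and we assume that
\[
c\ge C^{-1},\qquad\|c\|_{C^{1+\alpha}}\le C,\qquad|\zeta|=1,\qquad\operatorname{Re}\zeta\ge0 .
\]

\begin{lemma}\label{lem-L2}
Let $v\in H^2\cap H_0^1$ and $\varphi\in H^{1/2}$ satisfy
\[
\|\varphi-(cv')'\|_{L^2}\le d,\qquad\Big|\zeta\int v\theta-\fg(\varphi,\theta)\Big|\le d\,\|\theta\|_{H^{1/2}}\quad\text{for all }\theta\in H^1 .
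\]
Then $\|v\|_{H^2}\le Cd$.
\end{lemma}

\begin{proof}
By density we may take $\theta\in H^{1/2}$. Put $Y=\|v\|_{H^2}+\|\varphi\|_{H^{1/2}}$ and $y=\|v'\|_{L^2}+|\varphi|_{1/2}$. The choice $\theta=\bar\varphi$ and an integration by parts give
\[
\Big|\zeta\int c|v'|^2+\fg(\varphi,\bar\varphi)\Big|\le dY .
\]
Since $\operatorname{Re}\zeta\ge0$, it follows that $y^2\le CdY$. The choice $\theta=\bar v$ gives $\|v\|_{L^2}^2\le C(y+d)\|v\|_{H^1}$, hence $\|v\|_{L^2}\le C(y+d)$.

Next divide $\I_\ell$ into intervals $J$ of length between $1$ and $2$. On each of them, compare $\varphi$ with its average against a bump function, and integrate $(cv')'$ by parts in that average. This gives
\[
\|\varphi\|_{L^2(J)}\le C\big(|\varphi|_{1/2,J}+\|v'\|_{L^2(J)}+\|\varphi-(cv')'\|_{L^2(J)}\big).
\]
Summing the squares, we bound $\|\varphi\|_{L^2}$, and then $\|v''\|_{L^2}$, by $C(y+d)$. Therefore $Y\le C(y+d)\le C\sqrt{dY}+Cd$.
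\end{proof}

\begin{lemma}\label{lem-comm}
For $\chi$ smooth, $\varphi\in C^\alpha$ and $\theta\in H^1$,
\[
|\fg(\chi\varphi,\theta)-\fg(\varphi,\chi\theta)|\le C|\chi|_{1/2}\|\varphi\|_{C^\alpha}\|\theta\|_{H^{1/2}} .
\]
\end{lemma}

\begin{proof}
The functions $P\chi$, $P\varphi$, $P\theta$ lie in the algebra $H^1\cap L^\infty$. Using their products as extensions of $\chi\varphi$, $\chi\theta$ and $\varphi\theta$, we obtain from the Leibniz rule
\[
\fg(\chi\varphi,\theta)-\fg(\varphi,\chi\theta)=2\int P\varphi\;\nabla P\chi\cdot\nabla P\theta-\fg(\chi,\varphi\theta).
\]
By \eqref{trace}, the right-hand side is at most $C|\chi|_{1/2}(\|\varphi\|_{L^\infty}|\theta|_{1/2}+|\varphi\theta|_{1/2})$ in modulus. We conclude with \eqref{mult}.
\end{proof}

We apply this lemma to translates of the logarithmic cut-offs
\begin{equation}\label{logcut}
\chi_n(x)=\frac1n\sum_{j=1}^n\xi(2^{-j}|x|).
\end{equation}
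They equal $1$ near the origin. The summands, viewed as radial functions on $\R^2$, have gradients with disjoint supports and equal $L^2$ norms. The trace inequality and a direct computation therefore give
\begin{equation}\label{logsmall}
|\chi_n|_{1/2}+\|\chi_n'\|_{L^2(\R)}+\|\chi_n''\|_{L^2(\R)}\le Cn^{-1/2}.
\end{equation}

\begin{lemma}\label{lem-holder}
Let $w\in C^{3+\alpha}$ and $v=w'$ both vanish at the endpoints. Set $\varphi=(cv')'$ and $f=\zeta w-\cH\varphi$. Then $[w]_\alpha+\|v\|_{C^{2+\alpha}}\le C[f]_\alpha$.
\end{lemma}

\begin{proof}
We first reduce the claim to a bound for $\|v\|_{C^1}$. Let $\beta=(\alpha+\nu)/2$. Up to a constant, $\varphi=\zeta\cK w-\cK f$. Applying \eqref{Hiso} with the exponents $\beta$ and $\alpha$, we get
\[
|\varphi(x)-\varphi(y)|\le C([w]_\beta+[f]_\alpha)|x-y|^\alpha\qquad\text{for }|x-y|\le1 .
\]
The mean of $\varphi=(cv')'$ on any unit interval is bounded by $C\|v'\|_{L^\infty}$. Hence
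\[
\|\varphi\|_{C^\alpha}\le C([w]_\beta+[f]_\alpha+\|v'\|_{L^\infty}).
\]
We also have $[w]_\alpha\le[f]_\alpha+C[\varphi]_\alpha$, and $[w]_\beta\le\rho^{\alpha-\beta}[w]_\alpha+\rho^{1-\beta}\|v\|_{L^\infty}$ for every $\rho>0$. Taking $\rho$ large yields
\begin{equation}\label{step1}
[w]_\alpha+\|\varphi\|_{C^\alpha}\le C([f]_\alpha+\|v\|_{C^1}).
\end{equation}

Now fix $x_0\in\overline{\I_\ell}$ and put $\chi=\chi_n(\cdot-x_0)$. Multiply the definition of $f$ by $-(\chi\theta)'$, with $\theta\in H^1$, and use \eqref{gH}:
\[
\zeta\int\chi v\,\theta-\fg(\chi\varphi,\theta)=-\int f\,(\chi\theta)'+\fg(\varphi,\chi\theta)-\fg(\chi\varphi,\theta).
\]
In addition,
\[
\chi\varphi-(c(\chi v)')'=-2c\chi'v'-(c\chi')'v .
\]
By Lemmas \ref{lem-comm} and \ref{lem-dual} and by \eqref{logsmall}, the pair $(\chi v,\chi\varphi)$ satisfies the hypotheses of Lemma \ref{lem-L2} with
\[
d=C_n[f]_\alpha+Cn^{-1/2}(\|\varphi\|_{C^\alpha}+\|v\|_{C^1}).
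\]
Thus $|v(x_0)|+|v'(x_0)|\le C\|\chi v\|_{H^2}\le Cd$. Take the supremum over $x_0$, insert \eqref{step1} and fix $n$ large. We obtain $\|v\|_{C^1}\le C[f]_\alpha$. The lemma follows from \eqref{step1} and $v''=(\varphi-c'v')/c$.
\end{proof}

\subsection{The linearized operator}

\begin{proposition}\label{prop-res}
There is $C_0\ge1$ such that the following holds for all $h\in\cA\cap C^{2+\alpha}$. If $\operatorname{Re}\lambda\ge0$ and $|\lambda|^\mu\ge C_0N$, then $\lambda+A_h:X_1\to X_0$ is invertible and
\begin{equation}\label{res}
|\lambda|\|v\|_0+\|v\|_1\le C\|(\lambda+A_h)v\|_0 .
\end{equation}
\end{proposition}

\begin{proof}
We begin with $A_h^0$. Let $(\lambda+A_h^0)v=(f,b_-,b_+)$ and suppose first that $b_\pm=0$. Then $v(\pm1)=0$, and $w=\int_{-1}^xv$ satisfies $\lambda w-\cH(h)(cw'')'=f$. Let $\ell=|\lambda|^{-1/3}$. Since $\ell^{1+\alpha}N\le1$, the coefficient $c(\ell\,\cdot)$ is bounded in $C^{1+\alpha}(\I_\ell)$ by \eqref{lot}. Lemma \ref{lem-holder} applies to $|\lambda|w(\ell\,\cdot)$ and $f(\ell\,\cdot)$ with $\zeta=\lambda/|\lambda|$. Scaling back, we get $|\lambda|[w]_\alpha+\|v\|_1\le C[f]_\alpha$.

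For general $b_\pm$, let $q$ be the quadratic polynomial with zero mean and $q(\pm1)=b_\pm$. We apply the previous case to $v-q/\lambda$. Since $\|q\|_1+\|A_h^0q\|_0/|\lambda|\le C(|b_-|+|b_+|)$, this proves \eqref{res} for $A_h^0$. By \eqref{lot} and \eqref{interp},
\[
\|(A_h-A_h^0)v\|_0\le CN|\lambda|^{-\mu}(|\lambda|\|v\|_0+\|v\|_1),
\]
which is absorbed when $C_0$ is large.

It remains to prove surjectivity. The map $v\mapsto(-\cH(h)(cv')',v(-1),v(1))$ is an isomorphism from $X_1$ to $X_0$. Indeed, inverting it means solving $(cv')'=-\cK(h)f+m$ with given endpoint values. Exactly one constant $m$ gives $\int v=0$, because the solution of $(cv')'=1$, $v(\pm1)=0$, is negative. The operator $\lambda+A_h$ differs from this isomorphism by a compact operator and is injective by \eqref{res}. It is therefore invertible.
\end{proof}

In particular $-A_h$ generates an analytic semigroup on $X_0$ in the sense of \cite[Chapter 2]{Lu}, where the domain is not required to be dense.

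\begin{proposition}\label{prop-spec}
Let $h_s\in\cA$ be stationary and $A=A_{h_s}$. Then $\lambda_1$ is a positive eigenvalue of $A$, and for every $\tau>0$
\[
\|e^{-tA}y\|_1\le C_\tau e^{-\lambda_1t}\|y\|_0,\qquad t\ge\tau .
\]
\end{proposition}

\begin{proof}
Let $\mathfrak b$ and $\mathfrak m$ be the symmetric bilinear forms associated with the numerator and the denominator of \eqref{lambda1}. On the functions in $H^1$ with zero mean, $\mathfrak b$ is coercive, while $\mathfrak m$ is positive definite and compact. So the minimum is attained and positive.

Let $y\in H^1$ have zero mean. The trace of $\phi_y$ is $\cK(h_s)\int_{-1}^xy\in C^\alpha$. Since $\Pi(h_s)$ is constant, the term $D\cH(h_s)[v]\Pi(h_s)$ vanishes. The equation $Av=y$ thus reads
\[
(cv')'-gv=-\phi_y|_\Gamma+\text{const},\qquad\pm(cv')(\pm1)=\frac{\sigma}{\dot F(0)}\,y(\pm1).
\]
Its weak form is $\mathfrak b(v,\theta)=\mathfrak m(y,\theta)$ for all $\theta\in H^1$ with zero mean, and weak solutions belong to $X_1$. Hence the eigenvalues of $A$ are real, and $\lambda_1$ is the smallest.

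If $(A-\lambda_1)v=y$ and $Ay=\lambda_1y$, then $\mathfrak m(y,\bar y)=\mathfrak b(v,\bar y)-\lambda_1\mathfrak m(v,\bar y)=0$. So $\lambda_1$ is semisimple. As $A$ has compact resolvent, the rest of its spectrum lies in $[\lambda_2,\infty)$ for some $\lambda_2>\lambda_1$. The bound follows by splitting $e^{-tA}$ with the spectral projection at $\lambda_1$; see \cite[Section 2.3]{Lu}.
\end{proof}

\section{Time-weighted estimates}\label{sec-time}

Let $0<T\le1$ and $J_\tau=[\tau/2,\tau]$. For a Banach space $Y$ and $b\in\R$, let $\cC_b(Y)$ be the space of functions $f:(0,T]\to Y$ with finite norm
\[
\sup_{0<\tau\le T}\tau^b\Big(\|f\|_{L^\infty(J_\tau;Y)}+\tau^{1/2}[f]_{C^{1/2}(J_\tau;Y)}\Big).
\]
The indices $b$ add under bounded bilinear maps. We use the spaces
\begin{gather*}
\bB=\cC_0(C^1)\cap\cC_\mu(C^{2+\alpha}),\qquad\bD=\cC_{1/3}(C^2)\cap\cC_\mu(C^{2+\alpha}),\qquad\bF=\cC_\mu(X_0),\\
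\bE=\{v\in\cC_\mu(X_1)\ |\ \pa_tv\in\bF,\ \ v(t)\to0\text{ in }X_0\text{ as }t\to0\},
\end{gather*}
with $\|v\|_\bE=\|v\|_{\cC_\mu(X_1)}+\|\pa_tv\|_\bF$. Integration in time, \eqref{interp} and interpolation between H\"older spaces give, in this order,
\begin{equation}\label{embed}
\|v/t\|_\bF\le C\|\pa_tv\|_\bF,\quad\|v\|_\bB\le C\|v\|_\bE\quad(v\in\bE),\qquad\|v\|_\bD\le C\|v\|_\bB\quad(v\in\bB).
\end{equation}

\subsection{The nonlinear terms}

\begin{lemma}\label{lem-NL}
Let $h$ take values in $\cA$, with $\|h\|_\bB\le K$. Then, for $j\ge1$,
\begin{equation}\label{DjF}
\|D^j\cF(h)[v_1,\dots,v_j]\|_\bF\le C_{j,K}\|v_1\|_\bB\cdots\|v_j\|_\bB .
\end{equation}
The same holds with all norms restricted to a single interval $J_\tau$. Moreover,
\begin{equation}\label{Fsmall}
\|\cF(h)\|_\bF\le C_K(\|h\|_\bD+T^\mu),\qquad\|\cF(h)\|_\bF\le C_K\|h-h_s\|_\bD,
\end{equation}
where $h_s\in\cA$ is a stationary surface.
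\end{lemma}

\begin{proof}
Every step is carried out on each $J_\tau$ separately. The space $\bA=\cC_0(C^0)\cap\cC_{\alpha/3}(C^\alpha)$ is an algebra, and
\[
\|v'\|_\bA\le C\|v\|_\bB,\qquad\sum_{i=0}^2\|t^{1/3}\pa_x^iv\|_\bA\le C\|v\|_\bD,\qquad\|f\|_{\cC_\mu(C^\alpha)}\le C\|t^{1/3}f\|_\bA .
\]
For any smooth $\Theta$, the function $\Theta(h')$ is bounded in $\bA$. To estimate its time increments, write them as $h'(t)-h'(s)$ times an average of the derivative of $\Theta$.

The expression $D^j\Pi(h)[v_1,\dots,v_j]$ is a sum of terms
\[
\Theta(h')\,v_1'\cdots v_j'\,h'',\qquad\Theta(h')\,v_1'\cdots v_i''\cdots v_j',
\]
together with $-gv_1$ if $j=1$. No term contains more than one second derivative, so all are bounded in $\cC_\mu(C^\alpha)$. By Proposition \ref{prop-H}, each $D^i\cH$ is bounded and Lipschitz on $\cA$. Hence $D^i\cH(h)[v_1,\dots,v_i]$ is bounded in $\cC_0$ as an operator-valued function. The last two components of $\cF$ are smooth functions of $h'(\pm1)\in\cC_0(\R)$, and $\|\cdot\|_{\cC_\mu}\le T^\mu\|\cdot\|_{\cC_0}$. The Leibniz rule now gives \eqref{DjF} and the first bound in \eqref{Fsmall}.

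For the second bound let $\eta=h-h_s$. Since $\cH(h)$ annihilates constants, we may replace $\Pi(h)$ by
\[
\Pi(h)-\Pi(h_s)=\sigma\dot a(h')\eta''+\sigma h_s''\eta'\int_0^1\ddot a(h_s'+s\eta')\,ds-g\eta .
\]
Since $F(0)=0$, the last two components of $\cF(h)$ equal $\eta'(\pm1)$ times factors bounded in $\cC_0(\R)$. The same product estimates apply.
\end{proof}

By \eqref{DjF} and Taylor's formula, $\cF$ is a smooth $\bF$-valued map on any bounded open subset of $\bB$ whose elements take values in $\cA$.

\subsection{Frozen coefficients}
We use the following standard facts; see \cite{Si} and \cite[Sections 2.1, 4.1 and Theorem 4.3.1]{Lu}. Let $B$ be a closed operator on $X_0$ such that $\lambda+B$ is invertible and $\|\lambda(\lambda+B)^{-1}\|\le K$ for $\operatorname{Re}\lambda\ge0$.
\begin{enumerate}
\item[(i)] One has $\|t^jB^je^{-tB}\|\le C_{j,K}$ for $t>0$ and $j\ge0$.
\item[(ii)] Let $f$ be continuous and integrable on $(0,T]$. A classical solution of $\pa_tv+Bv=f$ on $(0,T]$ which is continuous at $t=0$ is given by Duhamel's formula.
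\item[(iii)] Let $f\in C^{1/2}([0,\tau];X_0)$ with $f(0)=0$. Then $v(t)=\int_0^te^{-(t-s)B}f(s)\,ds$ is a $C^1$ solution on $[0,\tau]$, and $[Bv]_{C^{1/2}}\le C_K[f]_{C^{1/2}}$.
\end{enumerate}

\begin{lemma}\label{lem-frozen}
Let $h\in\cA\cap C^{2+\alpha}$ be independent of time, with $C_0NT^\mu\le1$. Then $\pa_t+A_h:\bE\to\bF$ is invertible, and its inverse has norm at most $C$.
\end{lemma}

\begin{proof}
Multiplication by $e^{\pm t/T}$ is uniformly bounded on $\bF$ and, by \eqref{embed}, on $\bE$. We may therefore replace $A_h$ by $B=A_h+1/T$. By Proposition \ref{prop-res}, facts (i)--(iii) hold with uniform constants, and $\|v\|_1\le C\|Bv\|_0$. Injectivity follows from (ii).

Let $\|f\|_\bF=1$ and let $v$ be its Duhamel integral. It tends to $0$ in $X_0$ as $t\to0$, because $\mu<1$. Fix $\tau\le T$ and split $f=f_1+f_2$ with $f_1(s)=\xi(8s/\tau)f(s)$, and accordingly $v=v_1+v_2$. Since $f_1$ is supported in $s\le\tau/4$, on $J_\tau$ we have
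\[
\pa_tv_1=-Bv_1,\qquad\|B^jv_1\|_0\le C\tau^{1-\mu-j}\quad(j=1,2).
\]
The function $f_2$ vanishes for $s\le\tau/8$ and satisfies $[f_2]_{C^{1/2}([0,\tau])}\le C\tau^{-\mu-1/2}$. By (iii), $Bv_2$ obeys the same bound, and it vanishes at $t=0$. Thus $\|Bv\|_\bF\le C$, and $\pa_tv=f-Bv$ is bounded in $\bF$ as well.
\end{proof}

\subsection{Slowly varying coefficients}

\begin{proposition}\label{prop-slow}
There is $\delta_*>0$ with the following property. Let $h_*\in C^1((0,T];C^1)$ take values in $\cA$ and satisfy
\[
\|h_*\|_{\cC_\mu(C^{2+\alpha})}+\sup_{0<t\le T}\|t\,\pa_th_*(t)\|_{C^1}+T^\mu\le\delta_* .
\]
Then $\cL=\pa_t+A_{h_*(t)}:\bE\to\bF$ is invertible and $\|\cL^{-1}\|\le C$.
\end{proposition}

\begin{proof}
Choose $\psi\in C_c^\infty(-1,1)$ with $\sum_{m\in\mathbb Z}\psi(\cdot+m)^2=1$. For $L\ge1$ and $m\ge0$ set
\[
\psi_m(t)=\psi\big(L^{-1}\log(t/T)+m\big),\qquad t_m=\min\big(T,\,Te^{-(m-1)L}\big).
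\]
On $(0,T]$ we have $\sum\psi_m^2=1$, and $\psi_m$ is supported in $[e^{-2L}t_m,t_m]$. Also $\|\psi_m\|_{\cC_0}\le C$ and $\|t\pa_t\psi_m\|_{\cC_0}\le C/L$. Each $J_\tau$ meets at most three of the supports. So the norm of a sum of terms with these supports is at most $C$ times the supremum of their norms.

Let $A_m=A_{h_*(t_m)}$. If $C_0\delta_*\le1$, Lemma \ref{lem-frozen} provides an inverse $S_m$ of $\pa_t+A_m$ on $(0,t_m]$, with uniformly bounded norm. On each $J_\tau$ with $e^{-2L}t_m\le\tau\le t_m$, the $\bB$ norm of $h_*-h_*(t_m)$ is at most $CL\delta_*$. Define
\[
U_mv=\psi_m(A_{h_*}-A_m)v,\qquad V_mv=(\pa_t\psi_m)v .
\]
By \eqref{DjF} with $j=2$, the convexity of $\cA$ and \eqref{embed}, we have on $(0,t_m]$
\[
\|U_mv\|_\bF+\|V_mv\|_\bF\le C(L\delta_*+L^{-1})\|v\|_\bE .
\]
Set $Sf=\sum\psi_mS_m(\psi_mf)$. Then $\|S\|\le C$, independently of $L$, and
\[
\cL Sf=f+\sum_m(V_m+U_m)S_m(\psi_mf),\qquad S\cL v=v-\sum_m\psi_mS_m(V_m-U_m)v .
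\]
Fix $L$ large and then $\delta_*$ small. Both error operators then have norm at most $1/2$, which proves the claim.
\end{proof}

\section{Construction of solutions}\label{sec-constr}

We look for a solution of the form $h=\cR h_0+v$ with $v\in\bE$. Here $\cR h_0(t)$ is the regularization of $h_0$ at scale $t^{1/3}$ given by Lemma \ref{lem-reg}, which keeps the mass and the contact points fixed.

\subsection{Existence}

\begin{proposition}\label{prop-fix}
There exist $R,\delta_1\in(0,1)$ with the following property. Let $0<r\le\delta_1$, $T=r^3$ and
\[
h_0\in\mathcal O_r:=\{f\in\cA_{3M}\ |\ [f]_{*,r}<\delta_1\}.
\]
There is exactly one $v\in\bE$ with $\|v\|_\bE\le R$ such that $h=\cR h_0+v$ satisfies \eqref{evo}. The function $h$ is a solution with $h(0)=h_0$. If $h_0\in\cA_{kM}$ with $k\in\{1,2,3\}$, then $h(t)\in\cA_{(k+1)M}$. Furthermore:
\begin{enumerate}
\item[(a)] $\|v\|_\bE\le C([h_0]_{*,r}+r)$.
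\item[(b)] If $\widetilde h=\cR h_0+\widetilde v$ with $\|\widetilde v\|_\bE\le R$, then $\|h-\widetilde h\|_\bE\le C\|\pa_t\widetilde h-\cF(\widetilde h)\|_\bF$.
\item[(c)] The map $h_0\mapsto v$ is smooth from $\mathcal O_r\subset W^{1,\infty}$ to $\bE$, and $h\in C^\infty((0,T];C^{2+\alpha})$. The solutions with data $h_0,\widehat h_0\in\mathcal O_r$ satisfy
\[
\|t^j\pa_t^j(h-\widehat h)\|_\bB\le C_j\|h_0-\widehat h_0\|_{W^{1,\infty}},\qquad j\ge0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $R$ and $\delta_1$ be small. By Lemma \ref{lem-reg} and \eqref{embed}, the functions $\cR h_0+v$ with $\|v\|_\bE\le2R$ are uniformly bounded in $\bB$ and take values in $\cA_{(k+1)M}$. Moreover, Proposition \ref{prop-slow} applies to $h_*=\cR h_0$. For a parameter $\varsigma$ with $|\varsigma-1|<R$ define
\[
\cG(v,h_0,\varsigma)=\pa_t(\cR h_0+v)-\varsigma\cF(\cR h_0+v)\in\bF .
\]
By Lemmas \ref{lem-NL} and \ref{lem-reg}, $\cG$ is smooth with bounded derivatives, and for $\|v\|_\bE\le R$
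\[
\|\pa_v\cG(v,h_0,\varsigma)-\cL\|\le CR,\qquad\|\cG(0,h_0,\varsigma)\|_\bF\le C([h_0]_{*,r}+r).
\]
Fix $R$ so that $v\mapsto v-\cL^{-1}\cG(v,h_0,\varsigma)$ has Lipschitz constant $1/2$ on this ball. Then fix $\delta_1$ so that it moves the origin by at most $R/4$. The contraction principle gives a unique zero $v[h_0,\varsigma]$ of $\cG$ in the ball, and it lies in the interior. For $\varsigma=1$ it also gives (a) and (b).

By the implicit function theorem, $v[h_0,\varsigma]$ is smooth in $(h_0,\varsigma)$. Each of its derivatives is bounded, because $(\pa_v\cG)^{-1}$ is uniformly bounded. Let $h=\cR h_0+v[h_0,1]$. Since $v(t)$ is bounded in $C^1$ and tends to $0$ in $X_0$, we have $h(t)\to h_0$ uniformly.

For $\varsigma\le1$ close to $1$, the function $h(\varsigma\,\cdot)-\cR h_0$ is a zero of $\cG(\cdot,h_0,\varsigma)$. By (a) and \eqref{reg2}, its $\bE$ norm is at most $C\delta_1$, which we may assume is less than $R$. Hence
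\[
h(\varsigma t)=\cR h_0(t)+v[h_0,\varsigma](t).
\]
The right-hand side is smooth in $\varsigma$. So $h$ is smooth for $t>0$, and $t^j\pa_t^jh=\pa_\varsigma^jv[h_0,1]$ for $j\ge1$. In particular $h$ is a solution in the sense of Definition \ref{def-sol}. The estimate in (c) follows from the mean value theorem on the convex set $\mathcal O_r$.
\end{proof}

The solutions obtained for different $r$ are restrictions of one another, since restriction does not increase the $\bE$ norm.

\subsection{Uniqueness}

\begin{proposition}\label{prop-uniq}
Let $h$ be the solution of Proposition \ref{prop-fix} with $h_0\in\mathcal O_r\cap\cA_{2M}$. Let $\widetilde h$ be any solution on $[0,T_1]$, $T_1\le T$, with $\widetilde h(0)=h_0$. Then $\widetilde h=h$ on $[0,T_1]$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\widetilde h\in C^{1/2}([0,T_1];C^{2+\alpha})$;
\item[(b)] $\widetilde h(\tau_n)\in\mathcal O_r\cap\cA_{2M}$ for some sequence of positive times $\tau_n\to0$.
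\end{enumerate}
\end{proposition}

\begin{proof}
(a) Consider a solution $k$ that is $C^{1/2}$ with values in $C^{2+\alpha}$ up to $t=0$, with $k(0)\in\cA_{3M}$. As $\rho\to0$ we have $[k(0)]_{*,\rho}=O(\rho)$. By \eqref{evo} and \eqref{reg2}, the $\bE$ norm of $k-\cR k(0)$ on $(0,\rho^3]$ is $O(\rho)$ too. For a short time, $k$ is therefore the solution of Proposition \ref{prop-fix} with datum $k(0)$.

It follows that $\widetilde h=h$ on an initial interval. If the maximal such interval ended at some $t_0<T_1$, we would apply the same observation to $h(t_0+\cdot)$ and $\widetilde h(t_0+\cdot)$. This is allowed because $h(t_0)\in\cA_{3M}$, and it gives a contradiction.

(b) By (a), $\widetilde h(\tau_n+\cdot)$ is the solution of Proposition \ref{prop-fix} with datum $\widetilde h(\tau_n)$. So $\widetilde h$ is smooth in $t>0$, and
\[
\|\widetilde h(\tau_n+\cdot)-\cR\widetilde h(\tau_n)\|_\bE\le R\qquad\text{on }(0,T_1-\tau_n].
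\]
Since $\widetilde h(\tau_n)\to h_0$ uniformly, these functions and their time derivatives converge in $X_1$ at each fixed $t\in(0,T_1)$. In the limit, $\widetilde h-\cR h_0$ has $\bE$ norm at most $R$, and it tends to zero uniformly as $t\to0$. Hence $\widetilde h=h$.
\end{proof}

\section{Main results}\label{sec-main}

Recall that $M>1$ is arbitrary and that $\alpha$ and $\mu$ are as in \eqref{exponents}. We begin with the local theory, which requires no closeness to equilibrium.

\begin{theorem}\label{th-local}
There exist $0<\delta_0<\delta_1$ with the following property. Let $h_0\in\cA_M$ satisfy $[h_0]_{*,r}\le\delta_0$ for some $r\le\delta_0$, and let $T=r^3$. Then \eqref{darcy}--\eqref{contact} has a solution $h\in C^\infty((0,T];C^{2+\alpha})$ with $h(0)=h_0$, and for $0\le t\le T$
\begin{equation}\label{class}
h(t)\in\cA_{2M},\qquad[h(t)]_{*,r}<\delta_1 .
\end{equation}
It is the only solution with datum $h_0$ that satisfies \eqref{class} along a sequence of positive times tending to zero. It depends on $h_0$ as in Proposition \ref{prop-fix}(c).

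If $h_0\in\cA_M\cap C^1$, the hypothesis holds for all small $r$. In that case $h\in C([0,T];C^1)$, and $h$ is the only solution in this space.
\end{theorem}

\begin{proof}
Let $h=\cR h_0+v$ be given by Proposition \ref{prop-fix}. Since $[f]_{*,r}\le2\|f'\|_{L^\infty}$, estimate (a) of that proposition and \eqref{reg1} give $[h(t)]_{*,r}\le C\delta_0$. This is less than $\delta_1$ for small $\delta_0$. Uniqueness is Proposition \ref{prop-uniq}(b).

If $h_0\in C^1$, then $[h_0]_{*,\rho}\to0$ as $\rho\to0$. Estimate (a) on $(0,\rho^3]$ shows that $v(t)\to0$ in $C^1$, while $\cR h_0(t)\to h_0$ in $C^1$ by Lemma \ref{lem-reg}. Conversely, any solution in $C([0,T];C^1)$ with datum $h_0$ satisfies \eqref{class} for small $t$.
\end{proof}

\begin{theorem}\label{th-global}
Let $h_s\in\cA_M$ be a stationary surface. There exist $\eps,r\in(0,1)$ such that the following holds, with $T=r^3$. If $h_0=h_s+\eta_0\in\cA_M$, $\int_\I\eta_0=0$ and $\|\eta_0\|_*\le\eps$, there is a solution $h=h_s+\eta\in C^\infty((0,\infty);C^{2+\alpha})$ with $h(0)=h_0$. It is unique in the sense of Theorem \ref{th-local}, and
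\begin{align}
\|\eta(t)\|_*+\min(t,1)^\mu\|\eta(t)\|_{C^{2+\alpha}}&\le Ce^{-\lambda_1t}\|\eta_0\|_*,&&t>0,\label{G1}\\
\|\eta'(t)\|_{L^\infty}&\le\|\eta_0'\|_{L^\infty}+C\|\eta_0\|_*,&&t>0,\label{G2}\\
\|\pa_t^j\eta(t)\|_{C^{2+\alpha}}&\le C_je^{-\lambda_1t}\|\eta_0\|_*,&&t\ge T,\ j\ge0.\label{G3}
\end{align}
Two such solutions satisfy
\begin{equation}\label{G4}
\|h(t)-\widehat h(t)\|_{W^{1,\infty}}\le Ce^{-\lambda_1t}\|h_0-\widehat h_0\|_{W^{1,\infty}} .
\end{equation}
There are arbitrarily small data for which $\limsup_{t\to\infty}e^{\lambda_1t}\|\eta(t)\|_{W^{1,\infty}}>0$.
\end{theorem}

\begin{proof}
\emph{Step 1: the initial layer.} Fix $r\le\delta_0$ so small that $[h_s]_{*,r}\le\delta_0/2$ and $\|h_s-\cR h_s\|_\bE\le R$. This is possible by \eqref{reg2}. Then $h_s$ is the solution of Proposition \ref{prop-fix} with datum $h_s$, and Theorem \ref{th-local} applies to $h_0$ if $\eps\le\delta_0/2$.

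We use Proposition \ref{prop-fix}(b) with $\widetilde v=h_s-\cR h_s$, so that $\widetilde h=h_s+\cR\eta_0$. By \eqref{Fsmall} and \eqref{reg2},
\[
\|\eta-\cR\eta_0\|_\bE\le C\big(\|\pa_t\cR\eta_0\|_\bF+\|\cR\eta_0\|_\bD\big)\le C\|\eta_0\|_* .
\]
Combining this with \eqref{embed}, Lemma \ref{lem-reg} and the inequality $[f]_{*,1}\le[f]_{*,r}+4\|f\|_{L^\infty}/r$, we obtain \eqref{G1} and \eqref{G2} for $t\le T$. In particular, at time $\tau=T/2$ the perturbation has become small in $W^{1,\infty}$.

\emph{Step 2: iteration.} Let $Z$ be the space of Lipschitz functions with zero mean, with the $W^{1,\infty}$ norm. For small $y\in Z$, let $h_s+S(y)$ be the value at time $\tau$ of the solution with datum $h_s+y$. By Proposition \ref{prop-fix}(c), $S$ is smooth near $0$, and $S(0)=0$. The derivative of the solution with respect to the datum at $h_s$ is continuous in $X_0$ up to $t=0$ and solves the linearized equation. Hence $DS(0)=e^{-\tau A}$, where $A=A_{h_s}$.

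Let $q=e^{-\lambda_1\tau}$ and $W(y)=S(y)-e^{-\tau A}y$. Proposition \ref{prop-spec} and Taylor's formula give
\[
\|e^{-n\tau A}\|_{Z\to Z}\le C_1q^n,\qquad\|W(y)-W(\widehat y)\|_Z\le C(\|y\|_Z+\|\widehat y\|_Z)\|y-\widehat y\|_Z .
\]
The iterates of $S$ satisfy
\begin{equation}\label{duh}
S^n(y)=e^{-n\tau A}y+\sum_{m=0}^{n-1}e^{-(n-1-m)\tau A}W(S^m(y)).
\end{equation}
We claim that, for $y$ and $\widehat y$ in a small ball of $Z$, all iterates are defined and
\begin{equation}\label{iter}
\|S^n(y)-S^n(\widehat y)\|_Z\le2C_1q^n\|y-\widehat y\|_Z .
\end{equation}
Suppose this holds for all such pairs and all indices $m<n$. Taking $\widehat y=0$ gives $\|S^m(y)\|_Z\le2C_1q^m\|y\|_Z$, so $S^n(y)$ is defined. The sums in \eqref{duh} for $y$ and $\widehat y$ then differ by at most
\begin{equation}\label{sum}
C\sum_{m<n}q^{n-1+m}(\|y\|_Z+\|\widehat y\|_Z)\|y-\widehat y\|_Z\le Cq^n(\|y\|_Z+\|\widehat y\|_Z)\|y-\widehat y\|_Z .
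\end{equation}
This proves \eqref{iter} if the ball is small enough.

\emph{Step 3: conclusion.} For small $\eps$, Step 1 places $\eta(\tau)$ in that ball. At each time $n\tau$, $n\ge1$, we start the local solution with datum $h_s+S^{n-1}(\eta(\tau))$. It lives on $[n\tau,(n+2)\tau]$, and consecutive solutions agree on their overlap by Proposition \ref{prop-uniq}(a). They form a global solution, and the same proposition propagates uniqueness.

Every $t\ge T$ belongs to $[(n+1)\tau,(n+2)\tau]$ for some $n\ge1$. So Proposition \ref{prop-fix}(c) and \eqref{iter} give \eqref{G3} and \eqref{G4}, and with them \eqref{G1} and \eqref{G2} for $t\ge T$.

Finally, let $e$ be a real eigenfunction of $A$ for $\lambda_1$. By \eqref{duh} and \eqref{sum}, $\|S^n(se)-sq^ne\|_Z\le Cs^2q^n$ for small $s$. This proves the last assertion.
\end{proof}

Theorems \ref{th-local} and \ref{th-global} contain Theorem \ref{th-intro}. We finish by returning to the energies \eqref{energy} of \cite{BCG}. They are finite for $t>0$, and we let $\cE(0)$ and $\cE_\parallel(0)$ denote their upper limits as $t\to0$. Set
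\[
\mathcal D=\sum_{j=0}^2\Big(\|\pa_t^j\eta\|_{H^{5/2}}^2+(\pa_t^{j+1}\eta)^2(t,-1)+(\pa_t^{j+1}\eta)^2(t,1)\Big).
\]
This dominates the surface dissipation displayed in \cite[Theorem 1.1]{BCG}, where $\pa_t^2\eta$ is measured only in $H^{s_0}$.

\begin{theorem}\label{th-energy}
Let $h$ be a solution given by Theorem \ref{th-global}, and suppose that $\cE(0)\le K$ for some finite $K$. Then
\[
\sup_{t>0}\,e^{2\lambda_1t}\Big(\cE(t)+\int_{\Omega_{h(t)}}|u|^2\Big)+\int_0^\infty\mathcal D(t)\,dt\le C_K\,\cE_\parallel(0).
\]
\end{theorem}

\begin{proof}
Write $v_j=\pa_t^j\eta$. As in \cite{BCG}, we read the kinematic condition as a Neumann condition for the potential. By \eqref{evo}, \eqref{Hiso} and \eqref{trace},
\begin{equation}\label{neu}
[\Pi(h)]_\alpha\le C\|v_1\|_0,\qquad\int_{\Omega_h}|u|^2\le C[\Pi(h)]_\alpha^2\le C\cE_\parallel .
\end{equation}

Take $t_0>0$ so small that $\cE(t_0)\le K+1$, and consider $t\in[t_0,T]$. By \eqref{class} and Proposition \ref{prop-uniq}(a), we may apply Proposition \ref{prop-fix}(c) to $h(t_0+\cdot)$ and $h(t_0+s+\cdot)$. Dividing by $s$ and letting $s\to0$ gives
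\[
\|v_1(t)\|_{C^1}\le C\|v_1(t_0)\|_{C^1}\le C_K .
\]
The mean of $\Pi(h)$ is bounded, so \eqref{neu} implies $\|h\|_{C^{2+\alpha}}\le C_K$.

Next, $\Pi(h)-\Pi(h_s)=(\bar c\eta')'-g\eta$, where $\bar c=\sigma\int_0^1\dot a(h_s'+s\eta')\,ds$ is bounded below and bounded in $C^{1+\alpha}$. Also $v_2=-A_hv_1$. From \eqref{neu} with interpolation, and from \eqref{res}, we deduce
\begin{equation}\label{ellK}
\|\eta\|_1\le C_K(\|v_1\|_0+\|\eta\|_{H^1}),\qquad\|v_1\|_1\le C_K(\|v_1\|_0+\|v_2\|_0).
\end{equation}
In particular $\cE\le C_K\cE_\parallel$.

Differentiate \eqref{evo} in time. The list of terms in the proof of Lemma \ref{lem-NL} shows that $\|D^2\cF(h)[v_1,v_1]\|_0\le C_K\|v_1\|_{C^1}\|v_1\|_1$. With \eqref{lot} and \eqref{ellK}, this gives for $j=1,2$
\[
\pa_tv_j+A_h^0v_j=f_j,\qquad\|f_j\|_0\le C_K(\|v_1\|_{C^1}+\|v_2\|_{C^1}).
\]
The last two components of this equation give $|\pa_tv_j(t,\pm1)|\le\|f_j\|_0$. Put $\varphi_j=(cv_j')'$. Integration by parts yields
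\[
\frac12\frac d{dt}\int_\I c\,(v_j')^2=\frac12\int_\I\pa_tc\,(v_j')^2+\big[cv_j'\,\pa_tv_j\big]_{-1}^1-\int_\I\varphi_j\,\pa_tv_j .
\]
By \eqref{gH}, \eqref{dual} and density, the last integral differs from $\fg(\varphi_j,\varphi_j)$ by at most $C\|f_j\|_0\|\varphi_j\|_{H^{1/2}}$. Furthermore $|\pa_tc|\le C_K$. Since $c$ and $1/c$ are bounded in $C^{1+\alpha}\subset H^{3/2}$,
\[
\|\varphi_j\|_{H^{1/2}}\le C_K\|v_j\|_{H^{5/2}},\qquad\|v_j\|_{H^{5/2}}^2\le C_K\big(\fg(\varphi_j,\varphi_j)+\|v_j\|_{H^1}^2\big).
\]
We interpolate $C^1$ between $H^1$ and $H^{5/2}$, sum over $j$ and use Poincar\'e's inequality to get
\[
\frac d{dt}\sum_{j=1}^2\int_\I c\,(v_j')^2+C_K^{-1}\sum_{j=1}^2\|v_j\|_{H^{5/2}}^2\le C_K\sum_{j=1}^2\int_\I c\,(v_j')^2 .
\]
Gronwall's lemma, the identity $\pa_t\eta=v_1$ and \eqref{ellK} now give
\[
\sup_{[t_0,T]}\big(\cE+\|\eta\|_1^2\big)+\int_{t_0}^T\mathcal D\le C_K\cE_\parallel(t_0).
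\]
Let $t_0\to0$. This proves the claim on $(0,T]$ and shows that $\|\eta_0\|_*^2\le C_K\cE_\parallel(0)$. For $t\ge T$ the claim then follows from \eqref{G3} and \eqref{neu}.
\end{proof}

\begin{remark}
Consider a smooth solution with the mass of $h_s$ and with $\cE(0)$ small, as in \cite{BCG}. Its datum satisfies the hypotheses of Theorem \ref{th-global}, and it is continuous with values in $C^1$. It therefore coincides with the solution constructed here, and Theorem \ref{th-energy} applies to it.
\end{remark}

\appendix
\section{Technical estimates}\label{app}

\begin{lemma}\label{lem-dual}
On any bounded interval of length at least $2$,
\begin{equation}\label{mult}
\|\varphi\theta\|_{H^{1/2}}\le C\|\varphi\|_{C^\alpha}\|\theta\|_{H^{1/2}} .
\end{equation}
If $f\in C_0^\alpha$ and the support of $\theta\in H^1$ has diameter at most $L$, then
\begin{equation}\label{dual}
\Big|\int f\theta'\Big|\le C_L[f]_\alpha\|\theta\|_{H^{1/2}} .
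\end{equation}
The constants do not depend on the interval, and $\theta$ need not vanish at its endpoints.
\end{lemma}

\begin{proof}
Since $\alpha>1/2$, we have $\sup_x\int|\varphi(x)-\varphi(y)|^2|x-y|^{-2}dy\le C\|\varphi\|_{C^\alpha}^2$, which gives \eqref{mult}.

For \eqref{dual}, extend $f$ by zero to $\R$, which does not change $[f]_\alpha$. Extend $\theta$ by even reflection and a cut-off at unit scale. The extension is supported in an interval $J$ of length at most $L+4$, and its $H^{1/2}(\R)$ norm is at most $C\|\theta\|_{H^{1/2}}$. As $\int_\R\theta'=0$, we may replace $f$ by $\chi(f-f(x_0))$, where $x_0\in J$ and $\chi$ is a cut-off equal to $1$ on $J$. This function has $H^{1/2}(\R)$ norm at most $C_L[f]_\alpha$, and Plancherel's identity completes the proof.
\end{proof}

\begin{lemma}\label{lem-reg}
There is a linear map $f\mapsto\cR f$ from $W^{1,\infty}$ to smooth functions on $(0,1]\times\overline\I$ such that $\cR f(t)$ has the same mean and the same endpoint values as $f$. For $r\le1$, $z=[f]_{*,r}$ and $t\le T=r^3$,
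\begin{gather}
\|\cR f(t)-f\|_{L^\infty}\le Czt^{1/3},\quad\|(\cR f)'(t)\|_{L^\infty}\le\|f'\|_{L^\infty}+Cz,\quad[\cR f(t)]_{*,r}\le Cz,\label{reg1}\\
\|\cR f\|_\bD\le C(z+r\|f\|_{L^\infty}),\qquad\|\pa_t\cR f\|_\bF+\|t\pa_t\cR f(t)\|_{C^1}\le Cz.\label{reg2}
\end{gather}
In particular $\|\cR f\|_\bB\le C\|f\|_{W^{1,\infty}}$. For fixed $t>0$, every derivative of $\cR f$ is bounded by a constant times $\|f\|_{L^\infty}$. If $f\in C^1$, then $\cR f(t)\to f$ in $C^1$ as $t\to0$.
\end{lemma}

\begin{proof}
Extend $f$ to $\R$ by the point reflections $f(\pm1+x)+f(\pm1-x)=2f(\pm1)$. This preserves the Lipschitz constant and $C^1$ regularity.

We claim that on any interval $J$ of length $2s$, $s\le r$, the extension is within $zs$ of an affine function. If $J\subset\overline\I$, let $d$ be the difference between $f$ and its chord over $J$. Let $|d|$ attain its maximum at $x$, and let $s'\le s$ be the distance from $x$ to the nearer end of $J$. Then
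\[
|d(x)|\le|2d(x)-d(x+s')-d(x-s')|\le zs .
\]
If $J$ contains the point $1$, then $J\subset[1-2s,1+2s]$. By symmetry, the chord over $[1-2s,1]$ works on this whole interval. The remaining cases follow by reflection.

Write $k_s=s^{-1}k(\cdot/s)$. If $k\in C_c^\infty(-1,1)$ has vanishing moments of orders $0$ and $1$, the claim gives
\begin{equation}\label{moments}
\|k_s*f\|_{L^\infty(\R)}\le C_kzs,\qquad s\le r .
\end{equation}
Choose an even $\varrho\in C_c^\infty(-1,1)$ with $\int\varrho=1$ and $\int x^2\varrho=0$. With $s=t^{1/3}$, define
\[
\cR f(t)=\varrho_s*f-\tfrac34(1-x^2)\,m(s),\qquad m(s)=\int_\I(\varrho_s*f-f)\,dx .
\]
This preserves the mean and, by symmetry, the endpoint values.

The moments of $\varrho_s$ of orders $0,1,2$ do not depend on $s$. Hence \eqref{moments} gives
\[
\|(s\pa_s)^j\pa_x^i(\varrho_s*f)\|_{L^\infty}\le C_{i,j}\,zs^{1-i}\qquad\text{if }i\ge2,\ \text{ or if }j\ge1\text{ and }i\ge-1 .
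\]
For $i=-1$ this refers to the primitive obtained by integrating the kernel. That case gives $|(s\pa_s)^jm|\le C_jzs^2$ for $j\ge1$, and then for $j=0$ by integration in $s$.

Consequently, for $j\ge1$, the function $(t\pa_t)^j\cR f$ is bounded by $C_jzs$ and its primitive by $C_jzs^2$. It vanishes at $\pm1$, so its $X_0$ norm is at most $C_jzs^{2-\alpha}=C_jzt^{1-\mu}$. These bounds and interpolation prove \eqref{reg2} and the first estimate in \eqref{reg1}.

For the slope, write $\varrho$ as a nonnegative even mollifier plus a kernel with zero mean, and apply \eqref{moments} to the derivative of the latter. For the last estimate in \eqref{reg1}, note that by the claim the second differences of the extension with step $s'\le r$ are bounded by $4zs'$ on all of $\R$. The final assertions are standard properties of mollifiers.
\end{proof}

\end{document}
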